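\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\tM}{\widetilde{\cM}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\codim}{\mathrm{codim}\,}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Snk}{\cS_{2n,K}^k}
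\newcommand{\MS}{\cM\cS(2n,K)}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Brill--Noether loci of principal bundles]{Brill--Noether loci on moduli of principal bundles over a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A representation $V$ of a semisimple group $G$ and a line bundle $L$ over a curve $C$ determine Brill--Noether loci in the moduli stack of $G$-bundles. For every $G$ and every irreducible $V$, we prove analogues of the theorems of Griffiths--Harris, Gieseker and Fulton--Lazarsfeld in all codimensions up to a constant multiple of the genus $g$. If $C$ is general and $L$ is either general or a theta characteristic, then the loci in this range are irreducible, normal and Cohen--Macaulay of the expected dimension. In particular, the locus $\Snk$ of stable symplectic bundles of rank $2n$ with $k$ sections is irreducible of codimension $\frac12 k(k+1)$ whenever this number is less than $n\lfloor g/12\rfloor$. We obtain a similar result for orthogonal bundles.
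\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a complex smooth projective curve of genus $g\ge2$, with canonical bundle $K$. If $C$ is general, the loci
\[ \{M\in\Pic^d(C): h^0(C,M)\ge k\} \]
are described by three theorems. They have the expected dimension (Griffiths and Harris \cite{GH}), the Petri maps governing their tangent spaces are injective (Gieseker \cite{Gie}), and those of positive dimension are irreducible (Fulton and Lazarsfeld \cite{FL}). We refer to \cite{ACGH} for this theory.

All three statements fail in general for the loci $B^k_{r,d}$ of stable bundles of rank $r\ge 2$; see the survey \cite{GTiB}. One can often construct a component of the expected dimension \cite{TiB91}, but results on \emph{all} components have mostly been confined to small slope or few sections. A recent example is the irreducibility of $B^2_{r,r(g-1)}$ for $r\ge5$, proven in \cite{ABH}.

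One cause of the failure is the presence of bilinear forms. Bertram and Feinberg \cite{BF} and Mukai \cite{Muk} found that sections impose unexpectedly few conditions on rank two bundles of determinant $K$. Bajravani and Hitching \cite{BH} extended this to the moduli space $\MS$ of stable bundles of rank $2n$ with a $K$-valued symplectic form, in which the locus
\[ \Snk \ := \ \{W\in\MS : h^0(C,W)\ge k\} \]
has expected codimension $\frac12k(k+1)$. For a general curve and $k\le 2n\lfloor\sqrt{g-1}\rfloor-3$, they construct one component of this codimension. For an arbitrary component, their lower bounds on the codimension depend on the subbundle generated by the sections, and may be as small as $2k-1$. This leaves open the dimension and irreducibility of $\Snk$. They also leave aside the case of orthogonal bundles.

In the present work we study these questions for an arbitrary structure group. Let $G$ be a connected semisimple group, and $\cM$ a connected component of the moduli stack of principal $G$-bundles over $C$. Let $V$ be a nontrivial irreducible $G$-module of dimension $r$, and $L$ a line bundle of degree $g-1+e$. To $P\in\cM$ we attach the vector bundle $W=P(V)\otimes L$, which has Euler characteristic $re$. Our objects of study are the \textsl{Brill--Noether loci}
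\[ \cB^k \ := \ \{P\in\cM : h^0(C,P(V)\otimes L)\ge k\}. \]
We consider the following four cases. In {\S} \ref{SchemeStructure} we recall why $c_k$ is the expected codimension of $\cB^k$.
\[
\begin{array}{llll}
 & L & V & c_k\\ \hline
\text{(i)} & \text{general in }\Pic^{g-1+e}(C)\quad & \text{arbitrary} & k(k-re)\\
\text{(ii)} & \text{any theta characteristic}\quad & \text{not self-dual}\quad & k^2\\
\text{(iii)} & \text{any theta characteristic} & \text{symplectic} & k(k+1)/2\\
\text{(iv)} & \text{any theta characteristic} & \text{orthogonal} & k(k-1)/2
\end{array}
\]
In case (iv), the parity of $h^0(C,W)$ is constant on $\cM$ by \cite{Mum}. We call $k$ \textsl{admissible} if $k>\max\{0,re\}$ and if moreover, in case (iv), $k$ has this parity and $k\ge2$. In {\S} \ref{Dimension} we prove the following.

\begin{mainthm}\label{MainA}
There is a constant $A$ depending only on $G$ and $V$, and equal to $r^2+2$ if $G$ is simply connected, with the following property. Let $C$ be a general curve of genus $g\ge A$, and set $c=\lfloor g/A\rfloor$.
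\begin{enumerate}
\item[(a)] (Theorem \ref{General} (a)) If $|e|\le c$, then the Petri map is injective outside a closed substack of $\cM$ of codimension greater than $c$.
\item[(b)] (Theorem \ref{General} (b)) If $k$ is admissible and $c_k<c$, then $\cB^k$ is nonempty, irreducible, normal and Cohen--Macaulay of codimension $c_k$. For a general $P\in\cB^k$, the vector bundle $P(V)$ is stable.
\end{enumerate}
\end{mainthm}

This applies for instance to adjoint bundles of simple groups, to symmetric and exterior powers, to tensor products, to spin bundles and to bundles with exceptional structure group. Since $\dim\cM=(g-1)\dim G$, the range of codimensions is optimal up to the constant $A$. Within this range, the theorem shows that an invariant bilinear form is the only feature of an irreducible structure group which can make sections cheaper than they are for ordinary vector bundles (Corollary \ref{OnlyForms}).

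For the standard representations of the symplectic and orthogonal groups, we obtain in {\S} \ref{Classical} a range which grows with the rank.

\begin{mainthm}\label{MainB}
Let $C$ be a general curve of genus $g$.
\begin{enumerate}
\item[(a)] (Theorem \ref{Symplectic}) Suppose $n,k\ge1$ and $\frac12k(k+1)<n\lfloor g/12\rfloor$. Then $\Snk$ is nonempty, irreducible, normal and Cohen--Macaulay of dimension $n(2n+1)(g-1)-\frac12k(k+1)$.
\item[(b)] (Theorem \ref{Orthogonal}) Let $G=\SO_r$ and $V=\C^r$ with $r\ge3$, and let $L$ be a theta characteristic. If $k$ is admissible and $\frac12k(k-1)<\lfloor r/3\rfloor\lfloor g/254\rfloor$, then $\cB^k$ is nonempty, irreducible, normal and Cohen--Macaulay of codimension $\frac12k(k-1)$.
\end{enumerate}
\end{mainthm}

We have not tried to optimise the constants, and we do not reach the whole range in which the expected dimension is nonnegative. For $\Snk$, that range extends to $k$ of order $2n\sqrt g$, whereas Theorem \ref{MainB} stops near $\sqrt{ng/6}$. On the other hand, our proof works on the whole moduli stack, and there the order $\sqrt{ng}$ cannot be improved when $g\ge n$ (Remark \ref{Sharpness}).

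It should be noted that in rank two there are Petri theorems with no restriction on the codimension, due to Teixidor \cite{TiB08} for canonical determinant and to Welters \cite{Wel} for Prym varieties. We do not use them; our only input from Brill--Noether theory is the nonexistence part of \cite{GH}. Loci of the form $\cB^k$ have appeared for spin groups in \cite{Oxb}, and for $k=1$ in \cite{BiH}.

The proof has two ingredients. The first, in {\S} \ref{Substacks}, is a positivity property: a closed substack of $\cM$ of codimension $c$ meets \emph{every} product of $c$ Hecke curves, and meets a fixed family of torus bundles if $c\le g$. Here we use the Hecke curves of Narasimhan and Ramanan \cite{NR} and the generators of cohomology found by Atiyah and Bott \cite{AB}. It then suffices to produce one product of Hecke curves along which the Petri map is injective. We do this in {\S} \ref{Injectivity}, starting from a curve of genus $c$ and attaching small handles. Each handle imposes a nontrivial condition on a limit of Petri relations, and the torus bundles bound the number of parameters on which such a limit depends. The sewing procedure is classical; see \cite[Chapter III]{Fay}, and \cite{TZ} for half-differentials.

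\subsection*{Notation} We work over $\C$, and write $H^i(F)$ and $h^i(F)$ for $H^i(C,F)$ and $h^i(C,F)$. The Lie algebra of $G$ is $\fg$. The codimension of a closed substack is the least codimension of an irreducible component, and is infinite if the substack is empty.

\section{Brill--Noether loci of principal bundles}

\subsection{Moduli of principal bundles}

The connected components of the stack of $G$-bundles are indexed by $\pi_1(G)$. Each component $\cM$ is smooth and irreducible of dimension $(g-1)\dim G$, and the first order deformations of $P$ are parametrised by $H^1(\ad P)$. We fix a maximal torus $T\subset G$ and a cocharacter $\lambda$ of $T$ whose class in $\pi_1(G)$ corresponds to $\cM$. If this class is trivial, we take $\lambda=0$.

It will be essential to allow unstable bundles. The following standard estimate lets us return to stable ones.

\begin{lemma}\label{Stability}
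The locus of $P\in\cM$ such that $P(V)$ is not stable has codimension at least $g-1$. If $G=\Sp_{2n}$ and $V=\C^{2n}$, it has codimension at least $n(g-1)$.
\end{lemma}

\begin{proof}
For a closed subgroup $Q\subset G$, the stack of $Q$-bundles has dimension $(g-1)\dim Q-\deg(\ad P_Q)$ at $P_Q$. Hence the bundles having a reduction $P_Q$ with $\deg(\ad P_Q)\ge0$ lie in a countable union of substacks of codimension at least $(g-1)\dim G/Q$.

If $P$ is not stable, it has such a reduction to a maximal parabolic subgroup. If $P$ is stable, then by \cite{Ram} it arises from a representation of $\pi_1(C)$ in a maximal compact subgroup. Let $Q$ be the Zariski closure of the image. If $Q=G$, then $P(V)$ arises from an irreducible unitary representation, so it is stable by \cite{NS}. Otherwise $P$ has a reduction as above to the proper reductive subgroup $Q$. There are only countably many conjugacy classes of these, and the first statement follows.

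Now let $E$ be an $\cO_C$-valued symplectic bundle which is not stable. A nonzero subbundle $F$ of nonnegative degree and of minimal rank is stable, so the induced map $F\to F^*$ is zero or an isomorphism. In the first case $F$ is isotropic, and gives a reduction as above to a parabolic subgroup, for which $\dim G/Q\ge 2n-1$. In the second case $E=F\oplus F^\perp$ has a reduction to $Q=\Sp_{2a}\times\Sp_{2n-2a}$ with $0<a<n$, and $\dim G/Q=4a(n-a)\ge n$.
\end{proof}

\subsection{The scheme structure and the Petri map}\label{SchemeStructure}

The action of $\fg$ on $V$ gives a nonzero equivariant map $\beta\colon V\otimes V^*\to\fg^*$, and hence a multiplication map
\[ H^0(W)\otimes H^0(K\otimes W^*) \ \to \ H^0(K\otimes P(\fg^*)) \ = \ H^1(\ad P)^*. \]
In cases (i) and (ii), this is the \textsl{Petri map} $\mu$. In cases (iii) and (iv), we identify $V^*$ with $V$ and $K\otimes W^*$ with $W$. Then $\beta$ is symmetric in case (iii) and skewsymmetric in case (iv), and we define $\mu$ to be the restriction to $\Sym^2H^0(W)$ and $\wedge^2H^0(W)$ respectively. The restriction has the same image as the full map.

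\begin{proposition}\label{Matrix}
Let $S\to\cM$ be a smooth chart and $s\in S$ a point at which $h^0(W)=l$. On an \'etale neighbourhood of $s$ there is an $(l-re)\times l$ matrix $M$ of functions vanishing at $s$, symmetric in case (iii) and skewsymmetric in case (iv), whose kernel computes $H^0(W)$ compatibly with base change. The rank of the differential of $M$ at $s$ equals the rank of $\mu$.
\end{proposition}

\begin{proof}
In cases (i) and (ii), we take a minimal two-term complex computing the cohomology. In cases (iii) and (iv), by \cite{Muk}, \cite[{\S} 2.2]{BH} and \cite{Mum}, the space $H^0(W)$ is the intersection of two Lagrangian subbundles $\cL_1$ and $\cL_2$ of a symplectic, respectively orthogonal, bundle over $S$. Locally these have a common Lagrangian complement. (In the orthogonal case it may first be necessary to add a hyperbolic plane, and to add one of its two isotropic lines to each $\cL_i$.) Then $\cL_2$ is the graph of a symmetric, respectively skewsymmetric, map $\cL_1\to\cL_1^*$. We obtain $M$ by splitting off a maximal nondegenerate block.

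A tangent vector at $s$ is killed by $dM$ if and only if all sections of $W$ extend to the corresponding first order deformation. As in \cite[Chapter IV, {\S} 4]{ACGH}, this means that its class in $H^1(\ad P)$ annihilates the image of $\mu$. Since $T_sS\to H^1(\ad P)$ is surjective, the last statement follows.
\end{proof}

For admissible $k$, we give $\cB^k$ the structure defined by the appropriate minors of $M$, or by Pfaffians in case (iv). Write $k^+$ for the next admissible integer. In the relevant space of matrices, the scheme where the kernel has dimension at least $k$ is normal and Cohen--Macaulay of codimension $c_k$, and is singular exactly where the kernel has dimension at least $k^+$; see \cite[Chapter 6]{Wey}. By Proposition \ref{Matrix}, the map $M$ to this space is smooth at $s$ if $\mu$ is injective. We deduce:

\begin{corollary}\label{Local}
Let $k$ be admissible.
\begin{enumerate}
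\item[(a)] Each component of $\cB^k$ has codimension at most $c_k$. If equality holds for all components, then $\cB^k$ is Cohen--Macaulay.
\item[(b)] Near a point where $\mu$ is injective, $\cB^k$ is normal of codimension $c_k$, with singular locus $\cB^{k^+}$.
\end{enumerate}
\end{corollary}

\section{Closed substacks of the moduli stack}\label{Substacks}

In this section, $C$ is any curve of genus $g\ge1$. We fix a homomorphism $\varphi\colon\SL_2\to G$ whose differential has nonzero projection to each simple factor of $\fg$. We may assume that $\varphi$ restricts on the diagonal torus to a cocharacter $\nu$ of $T$.

\subsection{Hecke cubes}

Let $\epsilon_1,\epsilon_2$ be the standard basis of $\C((\zeta))^2$. For $t=[t':t'']\in\PP^1$, let $\Lambda_t$ be the $\C[[\zeta]]$-lattice spanned by
\[ \epsilon_1, \qquad \zeta\epsilon_2 \qquad\text{and}\qquad t'\epsilon_2+t''\zeta^{-1}\epsilon_1. \]
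On the two standard charts, $\Lambda_t$ is the image of $\C[[\zeta]]^2$ under
\[ \psi_t=\begin{pmatrix}1&(t''/t')\zeta^{-1}\\0&1\end{pmatrix} \qquad\text{and}\qquad \psi_t=\begin{pmatrix}\zeta^{-1}&0\\t'/t''&\zeta\end{pmatrix} \]
respectively. Thus the $\Lambda_t$ form a family of $\SL_2$-bundles on the disc, trivialised away from the origin. We write $0$ for the point $[1:0]$.

Let $x_1,\dots,x_d$ be distinct points of $C$, each with a local coordinate $\zeta$. A \textsl{framing} of $P\in\cM$ is a trivialisation over the formal disc at each $x_i$. For $t=(t_1,\dots,t_d)\in(\PP^1)^d$, we reglue $P$ at $x_i$ by $\varphi(\psi_{t_i})$, as in \cite{BL}. We obtain a family of bundles $P_t$, all identified with $P_0=P$ away from the $x_i$.

\begin{definition}
A morphism $f\colon X=(\PP^1)^d\to\cM$ obtained in this way is a \textsl{Hecke cube} of dimension $d$.
\end{definition}

The cube depends on the framing only up to a fixed finite order. Bundles framed to this order form a smooth irreducible stack $\tM$, and we have a morphism $\Phi\colon\tM\times X\to\cM$. For each $t$, the map $\Phi_t\colon\tM\to\cM$ is flat. Indeed, regluing is an automorphism of the space of bundles framed to infinite order, and this space is faithfully flat over both $\tM$ and $\cM$. A \textsl{general} cube at $x_1,\dots,x_d$ is one defined by a general point of $\tM$.

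\begin{lemma}\label{GeneralCube}
Let $Z\subseteq\cM$ be a closed substack.
\begin{enumerate}
\item[(a)] For a general cube $f$, we have $\codim f^{-1}(Z)\ge\codim Z$. The same holds for a closed substack of a product of two moduli stacks and a product of two general cubes.
\item[(b)] If $Z$ is nonempty, then there are points $x_1,\dots,x_d$ such that a general cube at these points meets $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By flatness, $\Phi^{-1}(Z)$ has codimension at least $\codim Z$ in each $\tM\times\{t\}$, and so also in $\tM\times X$. The same is then true in a general fibre of the projection to $\tM$. The proof for a product is identical.

(b) Choose $P\in Z$. At $t=0$, the derivative of a cube through $P$ in the direction $t_i$ is the class in $H^1(\ad P)$ of the principal part $\xi_i/\zeta$ at $x_i$. Here $\xi_i\in\ad P|_{x_i}$ corresponds under the framing to $d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. By the hypothesis on $\varphi$, the conjugates of this element span $\fg$. Hence no nonzero section of $K\otimes P(\fg^*)$ is orthogonal to all such classes. By Serre duality, we can therefore choose the points and the framing so that the classes span $H^1(\ad P)$.

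The map $(\mathrm{pr}_1,\Phi)\colon\tM\times X\to\tM\times\cM$ is then smooth at the corresponding point, which lies over $\tM\times Z$. It follows that the image of $\Phi^{-1}(Z)$ in $\tM$ contains a nonempty open substack.
\end{proof}

\subsection{Cycle classes}

We shall compare the cubes with a second family. Let $J$ be the Jacobian of $C$, with polarisation $\theta$. Fix $x\in C$, and let $\cN$ be the Poincar\'e bundle over $J\times C$ which is trivial on $J\times\{x\}$. The $T$-bundle $\lambda(\cO_C(x))\otimes\nu(\cN)$ induces a morphism
\[ j\colon J \ \to \ \cM. \]
For $X=(\PP^1)^d$, let $H\in H^2(X,\Q)$ be the sum of the pullbacks of the point classes of the factors.

\begin{lemma}\label{Classes}
There is a constant $b\in\Q$ with the following property. For each $\eta\in H^{2c}(\cM,\Q)$ there is an $a\in\Q$ such that
\[ j^*\eta \ = \ a(-2\theta)^c \qquad\text{and}\qquad f^*\eta \ = \ a(bH)^c \quad\text{for every cube $f$}. \]
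\end{lemma}

\begin{proof}
Each homogeneous invariant polynomial $p$ on $\fg$ of positive degree gives a characteristic class of the universal bundle over $\cM\times C$. As $G$ is semisimple, $\deg p\ge2$. By \cite[{\S} 2]{AB} and \cite{HS}, the K\"unneth components of these classes generate the ring $H^*(\cM,\Q)$. Thus it suffices to show that the class of $p$ vanishes on both families if $\deg p\ge3$, and that it equals $-2p(\nu)\theta\otimes[x]$ and $bp(\nu)H\otimes[x]$ respectively if $\deg p=2$.

On $J\times C$, the class is $p(\lambda[x]+\nu\xi)$, where $\xi=c_1(\cN)$. By \cite[Chapter VIII, {\S} 2]{ACGH}, we have $[x]^2=[x]\xi=\xi^3=0$ and $\xi^2=-2\theta\otimes[x]$. This gives the claim for $j$.

For a cube, we contract a small circle around each $x_i$. Topologically, the family is then pulled back from $X\times(C\vee S^2\vee\dots\vee S^2)$. Over $X\times C$, the bundle comes from $C$, so the class of $p$ vanishes there. Over the product of $X$ and the $i$th sphere, it is induced via $\varphi$ and the $i$th projection from one fixed $\SL_2$-bundle over $\PP^1\times S^2$. The class vanishes on this $4$-manifold if $\deg p\ge3$. If $\deg p=2$, then $\varphi^*p=p(\nu)q$, where $q$ is the invariant quadratic form on $\mathfrak{sl}_2$ taking the value $1$ on $\mathrm{diag}(1,-1)$. We let $b$ be the integral of the class of $q$ over $\PP^1\times S^2$.
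\end{proof}

\begin{theorem}\label{Meeting}
Let $Z\subseteq\cM$ be an irreducible closed substack of codimension $c$.
\begin{enumerate}
\item[(a)] $Z$ meets every Hecke cube of dimension at least $c$.
\item[(b)] If $c\le g$, then $Z$ meets $j(J)$.
\item[(c)] $Z$ meets every nonempty closed substack of $\cM$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $c\ge1$. The cycle class $[Z]\in H^{2c}(\cM,\Q)$ pulls back to zero under any morphism whose image avoids $Z$. By Lemma \ref{GeneralCube}, there is a cube $f$ such that $f^{-1}(Z)$ is nonempty and of pure codimension $c$. As $X$ and $\cM$ are smooth, $f^*[Z]$ is a sum of the classes of the components of $f^{-1}(Z)$ with positive coefficients. (This is \cite[Proposition 7.1 and {\S} 19.2]{Ful}. It applies by \cite{EG}, since $f(X)$ lies in an open substack which is a quotient stack of finite type.) Since $X$ is projective, $f^*[Z]\ne0$. Thus the numbers $a$ and $b$ which Lemma \ref{Classes} attaches to $[Z]$ are nonzero.

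Now $H^c\neq0$ on a cube of dimension at least $c$, and $\theta^c\ne0$ if $c\le g$. This proves (a) and (b). If $Z'$ is irreducible and closed of codimension $c'$, then $[Z]\cup[Z']$ pulls back to a nonzero multiple of $H^{c+c'}$ on a cube of dimension $c+c'$. As $[Z]\cup[Z']$ is supported on $Z\cap Z'$, we obtain (c).
\end{proof}

\section{Injectivity of multiplication maps}\label{Injectivity}

For use in {\S} \ref{Classical}, we consider maps slightly more general than the Petri map. Let $V_1$ and $V_2$ be irreducible $G$-modules of dimensions $r_1$ and $r_2$, and $\beta\colon V_1\otimes V_2\to R$ a nonzero map of $G$-modules. For $L$ of degree $g-1+e$ and $P\in\cM$, set
\[ W_1 \ := \ P(V_1)\otimes L \qquad\text{and}\qquad W_2 \ := \ P(V_2)\otimes KL^{-1}. \]
We assume that the data are of one of the following types.
\begin{enumerate}
\item[(I)] $L$ is general.
\item[(II)] $L$ is a theta characteristic and $V_1\not\cong V_2$.
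\item[(III)] $L$ is a theta characteristic, $V_1=V_2$, and $\beta$ is symmetric or skewsymmetric.
\end{enumerate}
In types (I) and (II), set $U(P):=H^0(W_1)\otimes H^0(W_2)$. In type (III), let $U(P)$ be the subspace of tensors with the same symmetry as $\beta$. We view the elements of $U(P)$ as sections of $W_1\boxtimes W_2$ over $C\times C$. Restricting to the diagonal and applying $\beta$, we obtain a map
\[ \mu\colon U(P) \ \to \ H^0(K\otimes P(R)). \]
Let $\cF\subseteq\cM$ be the locus where $\mu$ is not injective.

\begin{lemma}\label{Closed}
In any family of triples $(C,L,P)$, the locus where $\mu$ is not injective is closed.
\end{lemma}

\begin{proof}
Locally on the base, choose a relative effective divisor $D$ of large degree. The spaces $F_i:=H^0(W_i(D))$, $F_i':=H^0(W_i(D)|_D)$ and $H^0(K(2D)\otimes P(R))$ are the fibres of vector bundles. At each point, $\Ker(\mu)$ is the kernel of
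\[ F_1\otimes F_2 \ \to \ (F_1'\otimes F_2)\oplus(F_1\otimes F_2')\oplus H^0(K(2D)\otimes P(R)), \]
or in type (III), of its restriction to the symmetric or skewsymmetric tensors.
\end{proof}

Let $e_0$ be the maximum of $|\langle\lambda,\omega\rangle|$ over the weights $\omega$ of $V_1$ and $V_2$, and set
\begin{equation}\label{DefnA}
A \ := \ r_1r_2(1+3e_0+e_0^2)+2.
\end{equation}
The rest of this section is devoted to the following result.

\begin{theorem}\label{Multiplication}
Suppose $c\ge\max\{1,|e|\}$, and let $C$ be a general curve of genus $g\ge Ac$. Then $\codim\cF>c$.
\end{theorem}

\subsection{A bound on the number of sections}

Let $C_0$ be a general curve of genus $c$, and $\kappa_0$ a theta characteristic on $C_0$ of either parity. In type (I), let $N_0$ be any line bundle of degree $e$ over $C_0$. In types (II) and (III), let $N_0=\cO_{C_0}$. Over $C_0$, we define $W_1$, $W_2$ and $U(P)$ using the line bundle $\kappa_0\otimes N_0$.

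\begin{proposition}\label{Bound}
There is a Hecke cube $\{P_t:t\in X\}$ of dimension $c$ over $C_0$ such that $\dim U(P_t)\le(A-2)c$ for all $t\in X$.
\end{proposition}

\begin{proof}
Let $a$ and $a'$ be the maxima of $h^0$ on $\Pic^{c-1+e}(C_0)$ and $\Pic^{c-1-e}(C_0)$ respectively. By Riemann--Roch and Serre duality, $a-a'=e$, and some line bundle has $h^0=a$ and $h^1=a'$. Hence $aa'\le c$ by the Brill--Noether theorem \cite{GH}. Thus $(a+a')^2=e^2+4aa'\le 9c^2$.

If $P\in j(J)$, then $W_1$ and $W_2$ are direct sums of line bundles whose degrees differ by at most $e_0$ from $c-1+e$ and $c-1-e$ respectively. Therefore
\[ h^0(W_1)\cdot h^0(W_2) \ \le \ r_1r_2(a+e_0)(a'+e_0) \ \le \ (A-2)c. \]
So the closed substack where $h^0(W_1)\cdot h^0(W_2)>(A-2)c$ avoids $j(J)$. As $C_0$ has genus $c$, Theorem \ref{Meeting} (b) shows that it has codimension greater than $c$. By Lemma \ref{GeneralCube} (a), it avoids a general cube of dimension $c$.
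\end{proof}

We fix such a cube, obtained from a bundle $P$ framed at $x_1,\dots,x_c$.

\subsection{Handles}

\begin{definition}
A \textsl{handle} $\fh=(p,q,\gamma,u)$ consists of distinct points $p,q$ of $C_0\setminus\{x_1,\dots,x_c\}$ and isomorphisms $\gamma\colon P|_q\to P|_p$ and $u\colon N_0|_q\to N_0|_p$. In types (II) and (III), we require $u=1$.
\end{definition}

The handles form an irreducible variety $\cH$. A handle induces isomorphisms $\gamma_1$ and $\gamma_2$ from the fibres at $q$ to the fibres at $p$ of $P(V_1)\otimes N_0$ and $P(V_2)\otimes N_0^{-1}$ respectively. Since $P_t$ is identified with $P$ near $p$ and $q$, for $\sigma\in U(P_t)$ we may define
\begin{equation}\label{DefnRho}
\rho_\fh(\sigma) \ := \ \beta\bigl((1\otimes\gamma_2)\,\sigma(p,q)+(\gamma_1\otimes1)\,\sigma(q,p)\bigr) \ \in \ P(R)|_p\otimes\kappa_0|_p\otimes\kappa_0|_q.
\end{equation}
The next lemma is the only step in the proof of Theorem \ref{Multiplication} which uses representation theory.

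\begin{lemma}\label{OneHandle}
If $\sigma\in U(P_t)$ is nonzero, then $\rho_\fh(\sigma)\ne0$ for some handle $\fh$.
\end{lemma}

\begin{proof}
Choose $p\ne q$ away from the $x_i$ such that $y:=\sigma(p,q)$ is nonzero, and set $y':=\sigma(q,p)$. Trivialising the fibres, we view $y$ and $y'$ as elements of $V_1\otimes V_2$. Then (\ref{DefnRho}) becomes the function
\[ u^{-1}\beta((1\otimes\gamma)y)+u\,\beta((\gamma\otimes1)y') \]
of $\gamma\in G$ and $u$. Suppose that it vanishes identically. We claim that
\begin{equation}\label{FirstTerm}
\beta((1\otimes\gamma)y) \ = \ 0\quad\text{for all }\gamma\in G.
\end{equation}
In type (I), this follows by varying $u$. In type (II), the coordinates of the two summands are matrix coefficients of the nonisomorphic irreducible modules $V_2$ and $V_1$, so the summands vanish separately. In type (III), the two summands are equal, because $\sigma$ and $\beta$ have the same symmetry.

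By Burnside's theorem, the image of $G$ spans $\End(V_2)$. Hence (\ref{FirstTerm}) holds for all $\gamma\in\End(V_2)$. As $y\ne0$, there is therefore a nonzero $v\in V_1$ with $\beta(v\otimes V_2)=0$. The vectors with this property form a submodule of the irreducible module $V_1$. Thus $\beta=0$, a contradiction.
\end{proof}

Set $m:=g-c$, so that $m\ge(A-1)c$.

\begin{proposition}\label{ManyHandles}
There exist handles $\fh_i=(p_i,q_i,\gamma^{(i)},u^{(i)})$ for $1\le i\le m$, with all $2m$ points distinct, such that for each $t\in X$ the linear maps $\rho_{\fh_1},\dots,\rho_{\fh_m}$ have no common kernel on $U(P_t)$.
\end{proposition}

\begin{proof}
Stratify $X$ so that $h^0(W_1)$ and $h^0(W_2)$ are constant on each stratum. The pairs $(t,[\sigma])$ with $0\ne\sigma\in U(P_t)$ are then parametrised by a finite union $\Sigma$ of projective bundles over the strata. By Proposition \ref{Bound},
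\[ \dim\Sigma \ \le \ c+(A-2)c-1 \ < \ m. \]
Consider the closed subset of $\Sigma\times\cH^m$ where $\rho_{\fh_i}(\sigma)=0$ for all $i$. By Lemma \ref{OneHandle}, its fibres over $\Sigma$ have codimension at least $m$ in $\cH^m$. So its dimension is less than that of $\cH^m$, and a general $m$-tuple of handles has the required property.
\end{proof}

\subsection{The construction}

We now attach these handles to $C_0$. For each handle $\fh=(p,q,\gamma,u)$ of Proposition \ref{ManyHandles}, choose coordinates $z$ at $p$ and $w$ at $q$, defined on discs of radius $2$. We take the $2m$ discs to have disjoint closures not containing any $x_i$. Over the discs, choose trivialisations of $P$ and $N_0$ in which $\gamma$ and $u$ are the identity, using the given trivialisation of $N_0$ in types (II) and (III). Choose also sections $\sqrt{dz}$ and $\sqrt{dw}$ of $\kappa_0$ whose squares are $dz$ and $dw$.

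For $0<|\tau|<1$, remove the discs $|z|\le|\tau|^2/2$ and $|w|\le|\tau|^2/2$, and identify the two remaining annuli of each handle by
\begin{equation}\label{Gluing}
zw \ = \ \tau^2, \qquad \sqrt{dw} \ = \ \sqrt{-1}\,\tau z^{-1}\sqrt{dz}.
\end{equation}
We obtain a smooth curve $C_\tau$ of genus $c+m=g$. It is the union of the compact set $\Omega\subset C_0$ complementary to the open unit discs, and $m$ \textsl{necks} $|\tau|^2\le|z|\le1$.

As $dw=-\tau^2z^{-2}dz$, the second equation in (\ref{Gluing}) defines a theta characteristic $\kappa_\tau$ on $C_\tau$. It has the same parity as $\kappa_0$. Indeed, the parity is the Arf invariant of the associated quadratic form on $H_1(C_\tau,\bZ/2)$; see \cite{Joh}. Each handle contributes a plane containing the class of the circle $|z|=1$, and the form vanishes on this class because the spin structure on the circle extends over a disc.

Gluing $N_0$ and $P_t$ by means of the chosen trivialisations, we obtain a line bundle $N_\tau$ of degree $e$ and a Hecke cube $\{P_{t,\tau}:t\in X\}$ over $C_\tau$, of the same topological type as before. Over $C_\tau$ we use the line bundle $L=\kappa_\tau\otimes N_\tau$, which is $\kappa_\tau$ in types (II) and (III).

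\begin{proposition}\label{Limit}
If $\tau$ is small enough, then $\mu$ is injective on $U(P_{t,\tau})$ for all $t\in X$.
\end{proposition}

\begin{proof}
Suppose not. Since $X$ is compact, there are sequences $\tau_n\to0$ and $t_n\to t$, and nonzero elements $\sigma_n\in U(P_{t_n,\tau_n})$ with $\mu(\sigma_n)=0$. We shall construct a nonzero limit $\sigma\in U(P_t)$ which is killed by every $\rho_{\fh_i}$.

Let $E_1$ and $E_2$ be the bundles $W_1$ and $W_2$ of the member $0\in X$ of the cube, twisted by a large multiple of $x_1+\dots+x_c$. We use this notation over both $C_0$ and $C_\tau$. For every member of the cube, $W_i$ is then a subsheaf of $E_i$, defined by linear conditions on jets at $x_1,\dots,x_c$ which vary continuously over $X$. Fix Hermitian metrics on the $E_i$ over $C_0$, and scale $\sigma_n$ so that its maximum on $\Omega\times\Omega$ is $1$.

Let $s$ be a section of $E_1$ or $E_2$ over $C_\tau$, with $|s|\le1$ on $\Omega$. By (\ref{Gluing}), we have
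\begin{equation}\label{Monomials}
w^l\sqrt{dw} \ = \ \sqrt{-1}\,\tau^{2l+1}z^{-l-1}\sqrt{dz}.
\end{equation}
Hence the Laurent expansion of $s$ on a neck can be written as
\[ s \ = \ \sum_{l\ge0}a_l(s)z^l\sqrt{dz}+\sum_{l\ge0}b_l(s)w^l\sqrt{dw}. \]
Cauchy's inequalities on the circles $|z|=1$ and $|w|=1$ bound all $|a_l(s)|$ and $|b_l(s)|$ by a constant $B$ independent of $s$, $l$ and $\tau$. Therefore $|s/\sqrt{dz}|\le4B$ for $|\tau|\le|z|\le\frac12$. We apply the maximum principle on $\frac12\le|z|\le1$, and argue in the same way for $w$. This shows that $s$ is bounded by a constant independent of $s$ and $\tau$ on the complement in $C_0$ of the discs of radius $|\tau|$.

We apply these estimates to $\sigma_n$ in each variable. By Montel's theorem, a subsequence converges locally uniformly on $(C_0\setminus\{p_1,q_1,\dots,p_m,q_m\})^2$ to a bounded section $\sigma$ of $E_1\boxtimes E_2$. Being bounded, $\sigma$ extends to $C_0\times C_0$. Its maximum on $\Omega\times\Omega$ is $1$, so $\sigma\ne0$. The conditions at the $x_i$, and the symmetry in type (III), pass to the limit. Hence $\sigma\in U(P_t)$.

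Now consider the neck of a handle $\fh=(p,q,\gamma,u)$. By (\ref{Monomials}), the coefficient of $dz/z$ in $\mu(\sigma_n)$ is
\begin{equation}\label{Residue}
\sqrt{-1}\,\sum_{l\ge0}\tau_n^{2l+1}\,\beta\bigl((a_l\otimes b_l+b_l\otimes a_l)(\sigma_n)\bigr),
\end{equation}
and by hypothesis this is zero. The tensors in (\ref{Residue}) are bounded uniformly in $l$ and $n$. Moreover, $a_0$ and $b_0$ are the mean values over the circles $|z|=1$ and $|w|=1$. Thus
\[ (a_0\otimes b_0)(\sigma_n)\to\sigma(p,q) \qquad\text{and}\qquad (b_0\otimes a_0)(\sigma_n)\to\sigma(q,p). \]
Dividing (\ref{Residue}) by $\tau_n$ and passing to the limit, we find that $\rho_\fh(\sigma)=0$. As this holds for all $m$ handles, it contradicts Proposition \ref{ManyHandles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Multiplication}]
By Proposition \ref{Limit}, there is a pair $(C,L)$ of genus $g$ carrying a Hecke cube of dimension $c$ which avoids $\cF$. This is an open condition on $(C,L)$. Indeed, deformations of principal bundles over curves are unobstructed, so the framed bundle defining the cube extends \'etale locally to any deformation of $(C,L)$. By Lemma \ref{Closed} and the properness of $X$, the nearby cubes also avoid $\cF$.

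In type (I), the stack of pairs $(C,L)$ with $L$ of degree $g-1+e$ is irreducible, so a general pair carries such a cube. In types (II) and (III), the stack of curves with a theta characteristic is finite over that of curves, and has one irreducible component for each parity \cite{Cor}. As $\kappa_0$ could have either parity, a general curve carries such a cube for each of its theta characteristics. In all cases, $\codim\cF>c$ by Theorem \ref{Meeting} (a).
\end{proof}

\section{Dimension and irreducibility of Brill--Noether loci}\label{Dimension}

We return to cases (i)--(iv), and write $\cF$ for the locus where the Petri map is not injective. As in \cite{FL}, irreducibility will follow from connectedness together with control of the singularities.

\begin{proposition}\label{Consequences}
Let $C$ be a curve for which $\codim\cF>c$, and let $k$ be admissible with $c_k<c$. Then $\cB^k$ is nonempty, irreducible, normal and Cohen--Macaulay of codimension $c_k$. Outside $\cF$, its singular locus is $\cB^{k^+}$.
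\end{proposition}

\begin{proof}
As $V$ is nontrivial, $\nu$ has a positive weight on $V$. The bundle induced from $\cO_C(x)$ by the cocharacter $\lambda+l\nu$ belongs to $\cM$, and for large $l$ it belongs to $\cB^k$. Thus $\cB^k$ is nonempty.

By Corollary \ref{Local} (a), no component of $\cB^k$ is contained in $\cF$. By both parts of that corollary, $\cB^k$ is therefore Cohen--Macaulay of pure codimension $c_k$, and outside $\cF$ it is normal with singular locus $\cB^{k^+}$. Since $\codim\cF\ge c_k+2$, Serre's criterion shows that $\cB^k$ is normal everywhere. Its irreducible components are then pairwise disjoint. By Theorem \ref{Meeting} (c), there is only one.
\end{proof}

\begin{theorem}\label{General}
Let $A$ be the largest of the numbers (\ref{DefnA}) for $V_1=V$ and $V_2=V^*$, as $\cM$ ranges over the components of the stack of $G$-bundles. Let $C$ be a general curve of genus $g\ge A$, and set $c=\lfloor g/A\rfloor$.
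\begin{enumerate}
\item[(a)] If $|e|\le c$, then $\codim\cF>c$.
\item[(b)] If $k$ is admissible and $c_k<c$, then $\cB^k$ is nonempty, irreducible, normal and Cohen--Macaulay of codimension $c_k$, and $P(V)$ is stable for general $P\in\cB^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), we apply Theorem \ref{Multiplication} to $\beta\colon V\otimes V^*\to\fg^*$. Cases (i) and (ii) are of types (I) and (II) respectively, and cases (iii) and (iv) are of type (III).

For (b), note that $|e|\le c_k$. This is trivial except in case (i), where $c_k$ is a product of two positive integers differing by $r|e|$. Thus (a) and Proposition \ref{Consequences} apply. As $c_k<g-1$, the statement on stability follows from Lemma \ref{Stability}.
\end{proof}

If $G$ is simply connected, then $\lambda=0$ and $A=r^2+2$. This completes the proof of Theorem \ref{MainA}.

When $L$ is a theta characteristic, $\cB^k$ is set-theoretically the inverse image of the ordinary Brill--Noether locus of vector bundles of rank $r$ and degree $r(g-1)$, whose expected codimension is $k^2$. We can now say exactly when this intersection is larger than expected.

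\begin{corollary}\label{OnlyForms}
In the situation of Theorem \ref{General}, let $L$ be a theta characteristic, and suppose $k\ge2$ and $k^2<c$. Then $\codim\cB^k<k^2$ if and only if $G$ preserves a nonzero bilinear form on $V$.
\end{corollary}

\begin{proof}
If there is no such form, the codimension is $k^2$. If there is one, it is $\frac12k(k\pm1)$. (In case (iv), if $k$ is not admissible then $\cB^k=\cB^{k+1}$ as sets.)
\end{proof}

\subsection{Symplectic and orthogonal bundles}\label{Classical}

The constant $A$ grows with the dimension of $V$. For the standard representations of the classical groups, we avoid this by taking direct sums of cubes of small rank.

\begin{theorem}\label{Symplectic}
Let $C$ be a general curve of genus $g\ge12$, and $n\ge1$. The symplectic bundles of rank $2n$ for which $\Sym^2H^0(W)\to H^0(\Sym^2W)$ is not injective form a locus of codimension greater than $n\lfloor g/12\rfloor$. If $k\ge1$ and $\frac12k(k+1)<n\lfloor g/12\rfloor$, then $\Snk$ is nonempty, irreducible, normal and Cohen--Macaulay of codimension $\frac12k(k+1)$ in $\MS$.
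\end{theorem}

\begin{proof}
Fix a theta characteristic $L$. Twisting by $L$ identifies $\Sp_{2n}$-bundles with $K$-valued symplectic bundles, and the Petri map with the map in the statement. Set $d:=\lfloor g/12\rfloor$. We apply Theorem \ref{Multiplication} twice, in both cases with $A=6$ and $c=2d$.

First we take $G=\SL_2$, with $\beta$ the projection $\C^2\otimes\C^2\to\Sym^2\C^2$. This is of type (III). Then we take $G=\SL_2\times\SL_2$, with $V_1$ and $V_2$ the standard modules of the two factors and $\beta$ the identity. This is of type (II). We conclude that for rank two bundles $E$ and $E'$ of determinant $K$, the maps
\begin{equation}\label{TwoMaps}
\Sym^2H^0(E)\to H^0(\Sym^2E) \qquad\text{and}\qquad H^0(E)\otimes H^0(E')\to H^0(E\otimes E')
\end{equation}
are injective outside closed substacks of codimension greater than $2d$, in the stack of bundles $E$ and the stack of pairs $(E,E')$ respectively.

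Choose $n$ disjoint sets of $d$ points of $C$, and general Hecke cubes $X_1,\dots,X_n$ of $\SL_2$-bundles at these sets. By Lemma \ref{GeneralCube} (a), the first map in (\ref{TwoMaps}) is injective at every point of each $X_i$, and the second at every point of each $X_i\times X_j$ with $i\neq j$. For $E_i\in X_i$, consider the orthogonal direct sum
\[ W \ = \ E_1\oplus\dots\oplus E_n. \]
Its Petri map is a direct sum of maps (\ref{TwoMaps}), and so is injective. The $n$ inclusions $\SL_2\to\Sp_{2n}$ are conjugate. Taking one of them as $\varphi$, we see that the bundles $W$ form a Hecke cube of dimension $nd$ for $\Sp_{2n}$. By Theorem \ref{Meeting} (a), we obtain $\codim\cF>nd$.

Proposition \ref{Consequences} now gives the remaining assertions for $\cB^k$. By Lemma \ref{Stability}, the open substack of $\cB^k$ where $W$ is stable is nonempty. It is a gerbe over $\Snk$ with group $\{\pm1\}$, so $\Snk$ has the same properties.
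\end{proof}

\begin{theorem}\label{Orthogonal}
Let $C$ be a general curve of genus $g\ge254$, and $L$ a theta characteristic. Let $G=\SO_r$ and $V=\C^r$, where $r\ge3$. Then $\codim\cF>\lfloor r/3\rfloor\lfloor g/254\rfloor$ in either component $\cM$. In particular, the conclusions of Proposition \ref{Consequences} hold for all admissible $k$ with $\frac12k(k-1)<\lfloor r/3\rfloor\lfloor g/254\rfloor$.
\end{theorem}

\begin{proof}
Set $n:=\lfloor r/3\rfloor$ and $d:=\lfloor g/254\rfloor$. Write $V$ as an orthogonal sum of $n$ subspaces $V_{(i)}$, each of dimension $3$, $4$ or $5$. We apply Theorem \ref{Multiplication} with $c=2d$ to each group $\SO(V_{(i)})$ and the projection to $\wedge^2V_{(i)}$, and to each product $\SO(V_{(i)})\times\SO(V_{(j)})$ with $i\neq j$ and the identity of $V_{(i)}\otimes V_{(j)}$. For every topological type we can choose $\lambda$ so that $e_0\le1$. Then $A\le25\cdot5+2=127$, so $g\ge Ac$.

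Take general cubes of dimension $d$ for the $\SO(V_{(i)})$ at disjoint sets of points, using the homomorphisms $\SL_2\to\SO_3\subseteq\SO(V_{(i)})$. These are conjugate in $\SO_r$, and satisfy the hypothesis of {\S} \ref{Substacks}, including in the case of $\SO_4$. Choose the topological types so that the direct sums lie in $\cM$. As in the previous proof, the direct sums form a cube of dimension $nd$ on which the Petri map is injective. We conclude by Theorem \ref{Meeting} (a).
\end{proof}

\begin{remark}
The description of the tangent cones of $\Snk$ in \cite[{\S} 2.5]{BH} assumes that certain restrictions of the Petri map are injective. By Theorem \ref{Symplectic}, on a general curve this hypothesis holds at a general point of $\cS^l_{2n,K}$ whenever $\frac12l(l+1)<n\lfloor g/12\rfloor$.
\end{remark}

\begin{remark}\label{Sharpness}
A $K$-valued symplectic bundle with a line subbundle of degree $g-1+k$ has at least $k$ sections. By the formula of \cite{AB}, the corresponding Harder--Narasimhan stratum has codimension $(2n-1)(g-1)+2nk$. Hence $\cB^k$ has a component of excess dimension as soon as $\frac12k(k+1)$ exceeds this number. Thus for $g\ge n$, the range in Theorem \ref{Symplectic} is best possible on the stack up to an absolute constant. To go substantially further for $\Snk$, one would have to make essential use of stability.
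\end{remark}

\begin{remark}
Some generality assumption on $C$ is necessary. Suppose $C$ is hyperelliptic, with degree two pencil $M$. The symplectic bundles $W$ with $h^0(W\otimes M^{1-k})\ge1$ form a nonempty determinantal substack of codimension at most $4n(k-1)+1$, which is contained in $\cB^k$. For $k\ge8n$ this is less than $\frac12k(k+1)$, however large the genus.
\end{remark}

\end{document}
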